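\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\fout}{\mathrm{out}}
\newcommand{\fin}{\mathrm{in}}

\title{Near optimal rates in polynomial time\\ for denoising with pairwise energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Total variation is one of many image models given by an energy that sums over pairs of pixels. We construct a polynomial time denoiser that satisfies a local entropy oracle inequality for every submodular pairwise energy and every binary pairwise Markov random field, on any graph. It is also minimax up to logarithmic factors over sublevel sets of arbitrary sums of convex functions of two variables. For binary images we determine exactly which local constraints, of any arity, admit such a denoiser, assuming that planted clique and noisy parity are hard. The analysis rests on duality for multicommodity flows: a large flow improves the current estimate, and a small one yields a minimax lower bound.
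\end{abstract}

\section{Introduction}

Since the work of \cite{GG84} and \cite{ROF92}, images have commonly been modeled as arrays of low energy, the energy being a sum of local penalties. The best possible accuracy under such a model, and whether it can be reached efficiently, are known only for particular penalties, mostly on particular graphs. In this paper we treat large families of penalties on all graphs at once. We observe
\begin{equation}\label{eq:model}
y=\theta^*+\varepsilon\in\R^n,\qquad \varepsilon\sim\mathcal N(0,\sigma^2I_n),
\end{equation}
with $\sigma$ known. The mean squared error of an estimator is $\mathsf{MSE}(\hat\theta)=\|\hat\theta-\theta^*\|^2/n$.

The models of interest constrain the value of
\begin{equation}\label{eq:F}
F(\theta)=\sum_{e=1}^m\phi_e(\theta_{u_e},\theta_{v_e}).
\end{equation}
The choice $\phi_e(a,b)=|a-b|$ gives total variation (TV). H\"utter and Rigollet \cite{HR16} proved that TV penalized least squares on the two-dimensional grid is near optimal for H\"older, cartoon and bi-isotonic images. They also noted the limits of their results: the bounds are loose on the path, suboptimal for H\"older functions in dimension $d\ge3$, and do not adapt to isotonic matrices with few constant rectangles. H\"older and isotonic constraints are themselves of the form \eqref{eq:F}, as are the nonconvex energies used in segmentation. This suggests asking whether optimal denoising is tractable for all such models.

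Our main result, Theorem~\ref{thm:main}, gives a positive answer up to logarithmic factors for a family that we call quadrant energies. It bounds the error of a polynomial time estimator by the local entropy of the model around the signal. The energy need not be convex, and minimizing it may be NP-hard. Two further results follow.
\begin{itemize}
\item For arbitrary convex $\phi_e$, the estimator is minimax over $\{F\le V\}$ up to logarithmic factors (Theorem~\ref{thm:convex}). This includes TV on every graph, directed graph and hypergraph, and isotonic regression on every partial order.
\item For binary images, we classify the local constraints for which near minimax denoising is tractable (Theorem~\ref{thm:dichotomy}). The negative half is conditional on two standard conjectures.
\end{itemize}
The logarithmic factors are large, so the estimator settles a question of complexity and is not meant for practice. For nonconvex models these factors also enter the energy budget and the noise level of the benchmark.

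\subsection{Notation}

We write $[n]=\{1,\dots,n\}$, $\|\cdot\|$ for the Euclidean norm, and $w(B)=\sum_{v\in B}w_v$. The minimax risk over $\Theta\subset\R^n$ in \eqref{eq:model} is
\[
\cR(\Theta,\sigma)=\inf_{\tilde\theta}\sup_{\theta^*\in\Theta}\E\|\tilde\theta-\theta^*\|^2 .
\]
Energies may depend on $N\ge n$ variables, of which the last $N-n$ are latent. A vector of length $N$ is identified with its first $n$ coordinates whenever it appears in a norm or is compared with a vector of $\R^n$. The letter $C$ denotes a numerical constant that may vary between occurrences. In running times, operations on real numbers and Gaussian draws have unit cost.

\subsection{Previous work}

The rates of \cite{HR16} were shown to be near minimax over TV balls on grids in \cite{SWT16}. On general graphs, \cite{PSST18} proved that the rate of the path is always attainable, though many graphs allow faster rates. The closest nonconvex result is that of \cite{FG18}, who used graph cuts to obtain optimal rates for the $\ell_0$ edge penalty on graphs of bounded average degree. Isotonic regression on lattices and other graphs is studied in \cite{DZ20}. Each of these works concerns one penalty.

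Without computational constraints, local entropy determines minimax rates in great generality \cite{Bir83,Ney23}. The estimators search over exponentially large nets, and least squares is not a substitute \cite{Cha14}. Efficient near minimax estimators are known for ellitopes \cite{JN18}, for symmetric bodies of type 2 with a quadratic maximization oracle \cite{Ney25}, for balls of symmetric norms \cite{Ney26} and for flows on trees \cite{Wan26}. These results cover neither TV balls nor order polytopes of general graphs, and they require convexity. Evidence that no efficient method handles all convex bodies is given in \cite{Ney25}.

We borrow several devices. Iterated localization appears in \cite{Ney23,Ney25}, and the splitting of a Gaussian observation in \cite{Nem00}. Our network is the implication graph of \cite{APT79} on threshold variables, as in \cite{HMNT93,Ish03}. Turning dual lengths into cuts goes back to \cite{LR99}. Classifications of Boolean constraints are known for approximation \cite{KSTW01} and for learning; see \cite{tC26}. To our knowledge, the use of flows to design the tests, and the matching packing bound, are new.

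\section{Local oracle inequality}

Fix a set $A\subset\R$ of $q\ge2$ gray levels. A \emph{ray} is a set of the form $A\cap[x,\infty)$ or $A\cap(-\infty,x]$. In particular $\emptyset$ and $A$ are rays, and the complement $I^c=A\setminus I$ of a ray is a ray.

\begin{definition}[Quadrant energy]
A \emph{quadrant energy} is a function on $A^N$ of the form
\[
E(\theta)=\sum_{e=1}^m c_e\,\1(\theta_{u_e}\in I_e,\ \theta_{v_e}\in I'_e),
\]
where $I_e,I_e'$ are rays, $c_e\in(0,\infty]$, $\infty\cdot0=0$, and $u_e=v_e$ is allowed. Its \emph{size} is $S=Nq+m$. We write $\Theta(V)\subset A^n$ for the projection of $\{E\le V\}$ onto the observed coordinates.
\end{definition}

Sums of the following are quadrant energies of polynomial size.
\begin{enumerate}
\item Any nonnegative function of one variable, because a level is the intersection of two rays.
\item Any nonnegative function of two variables when $q=2$. This gives all binary pairwise Markov random fields, with interactions of either sign.
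\item The function $F-\min F$, if the $\phi_e$ in \eqref{eq:F} are finite and submodular. Up to a constant, $F(\theta)$ is then the capacity of the cut $\{(u,a):\theta_u\ge a\}$ in a network \cite{Ish03,SF06}. Each arc of that network is a quadrant term, and passing to the residual capacities of a maximum flow subtracts the minimum.
\end{enumerate}

\begin{definition}[Critical radius]
Let $\Lambda\ge1$ and $E(\bar\theta)<\infty$. The \emph{critical radius} $\rho_\Lambda(\bar\theta)$ is the supremum of all $r\ge0$ such that
\[
\{\theta\in\Theta(\Lambda E(\bar\theta)):\|\theta-\bar\theta\|\le r\}
\]
contains at least $\exp\big(r^2/(\Lambda\sigma)^2\big)$ points at pairwise distance at least $r/\Lambda$.
\end{definition}

Up to the factors $\Lambda$, this is the usual local entropy fixed point at $\bar\theta$.

\begin{theorem}[Local oracle inequality]\label{thm:main}
Fix $\delta\in(0,1/2]$ and a quadrant energy $E$ of size $S$. Let $\ell=\lceil\log_2(S/\delta)\rceil$ and $\Lambda=C\ell^{25}$, with $C$ a large enough constant. The estimator $\hat\theta$ of Section~\ref{sec:est} is computed from $(y,E,\sigma,\delta)$ in time polynomial in $S$ and $\ell$. For every $\theta^*\in\R^n$, with probability at least $1-\delta$,
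\[
\|\hat\theta-\theta^*\|\le\min_{\bar\theta:\,E(\bar\theta)<\infty}\Big\{\rho_\Lambda(\bar\theta)+\Lambda\|\bar\theta-\theta^*\|\Big\}+\Lambda\sigma .
\]
\end{theorem}

The proof is in the Appendix, Subsection~\ref{pf:main}. The estimator uses no bound on the energy of the signal, so the following holds for all budgets at once.

\begin{corollary}\label{cor:minimax}
For every $V\in[0,\infty)$ and $\theta^*\in\Theta(V)$, with probability at least $1-\delta$,
\begin{equation}\label{eq:minimax}
\|\hat\theta-\theta^*\|^2\le32\Lambda^2\big(\cR(\Theta(\Lambda V),\Lambda\sigma)+\sigma^2\big).
\end{equation}
\end{corollary}

\begin{proof}
Take $M$ points as in the definition of $\rho_\Lambda(\bar\theta)$, with $r\ge2\Lambda\sigma$, so that $\log M\ge4$. At noise level $\Lambda\sigma$, the Kullback--Leibler divergence from each of them to $\bar\theta$ is at most $\frac12\log M$. By Fano's inequality every test among them errs with probability at least $1/4$, so their minimax risk is at least $r^2/(16\Lambda^2)$. Hence
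\begin{equation}\label{eq:fano}
\rho_\Lambda(\bar\theta)^2\le16\Lambda^2\,\cR\big(\Theta(\Lambda E(\bar\theta)),\Lambda\sigma\big)+4\Lambda^2\sigma^2 .
\end{equation}
Now apply Theorem~\ref{thm:main} with $\bar\theta$ a completion of $\theta^*$ of energy at most $V$.
\end{proof}

Penalized least squares does not satisfy \eqref{eq:minimax}, even when a graph cut computes it exactly \cite{GPS89}. Take binary pixels $x_1,\dots,x_a,z_1,\dots,z_b$ with the hard constraints $z_1=\dots=z_b\le x_i$ for all $i$, and let $\sigma=b^{1/3}$ and $a=\lceil10b^{2/3}\rceil$. The minimax risk is at most $a+\sigma^2=O(b^{2/3})$. Suppose all pixels equal one. Switching the $z_j$ to zero raises the residual sum of squares by $(1+o(1))b$, but it frees the $x_i$ to fit the noise, which lowers it by more than $7b$. For every tuning parameter, the squared error is thus at least $b$ with probability tending to one.

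\section{The flow denoiser}\label{sec:est}

The estimator alternates a rounding step, which returns to the model, and a refinement step, which uses the data. Its parameters are
\[
\alpha=C_0\ell,\quad \kappa=(40\alpha)^{-2},\quad K=C_1\ell,\quad J=K/\kappa,\quad \gamma=\kappa/J,\quad \eta=\frac{\kappa^2}{2JK},
\]
\[
H=2JK^2+2,\qquad \nu=\sigma\sqrt{2H\log(2S^3HJ/\delta)},\qquad \Lambda_0=1+\alpha^2+32\ell/\eta^3 .
\]
The integer $C_0$ comes from Lemma~\ref{lem:round}. The integer $C_1$ is large enough that
\begin{equation}\label{eq:K}
2Kn2^{-K}\le\kappa^2\quad\text{and}\quad 2^K\sigma\ge\nu\sqrt n .
\end{equation}
Since $1/\gamma$, $1/\eta$ and $\nu/\sigma$ are of order $\ell^5$, $\ell^8$ and $\ell^3$, the choice $\Lambda=C\ell^{25}$ ensures
\begin{equation}\label{eq:Lambda}
\Lambda\ge\max\Big\{2\Lambda_0,\ \frac{128\,\ell}{\gamma\eta},\ \frac{2000\,\ell\nu}{\eta^{5/2}\sigma}\Big\}.
\end{equation}

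Let $g_1,\dots,g_H$ be independent standard Gaussian vectors with average $\bar g$. The vectors $y+\sigma\sqrt H(g_h-\bar g)$ are independent with law $\mathcal N(\theta^*,H\sigma^2I_n)$. We call them \emph{copies}.

\subsection{Rounding}

\begin{lemma}\label{lem:round}
There is a polynomial time map $\mathsf{Round}(z,R,V)=\theta^0\in A^N$ with the following property. If some $\bar\theta$ has $E(\bar\theta)\le V$ and $\|\bar\theta-z\|\le R$, then $E(\theta^0)\le\alpha^2V$ and $\|\theta^0-z\|\le\alpha R$.
\end{lemma}

\begin{proof}
For a weighted 2-CNF formula in $p$ variables, the minimum weight of violated clauses can be approximated within a factor $O(\log^2p)$ in polynomial time \cite{KPRT97}. In the Boolean variables $\1(\theta_u\ge a)$, the function $E(\theta)/V+\|\theta-z\|^2/R^2$ is such a weight. The order constraints between these variables are 2-clauses of infinite weight. Truncate all weights at $2\alpha^2$ and round them up to multiples of the inverse number of clauses. The optimum is at most $3$, so the output has value at most $\alpha^2$ if $C_0$ is large. In particular it violates no truncated clause.
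\end{proof}

\subsection{Refinement}

A \emph{literal} is a pair $(u,I)$ with $u\in[N]$ and $I$ a ray. It is \emph{true} at $\theta$ if $\theta_u\in I$. We build a network on the literals. Each term of $E$ contributes two arcs of cost $c_e$,
\[
(u_e,I_e)\to(v_e,(I_e')^c)\quad\text{and}\quad(v_e,I'_e)\to(u_e,I_e^c).
\]
We also add \emph{inclusion arcs} $(u,I)\to(u,I')$ of infinite cost whenever $I\subset I'$. The arcs leaving the set of literals true at $\theta$ have total cost $2E(\theta)$.

Fix $\theta^0\in A^N$, numbers $r,V,t>0$ and a sign $s$. Put
\[
k=r^2/t^2,\qquad \lambda=\eta^2k/(2V),\qquad L=\nu^2/(\eta t)^2 .
\]
For $u\in[n]$, let $P_u$ be the literal $s(\theta_u-\theta^0_u)\ge t$, and let $Q_u$ be the weaker literal $s(\theta_u-\theta^0_u)\ge(1-\gamma)t$.

Given $w\in[0,1]^n$, a \emph{$w$-flow} sends an amount $f_{uv}\ge0$ along directed paths from $P_u$ to $Q_v$, for all $u,v\in[n]$ simultaneously. Paths of length zero are allowed. Each arc carries at most $\lambda$ times its cost in total, and
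\begin{equation}\label{eq:flow}
\fout_u:=\sum_vf_{uv}\le w_u,\qquad \fin_v:=\sum_uf_{uv}\le w_v,\qquad f_{uv}\le w_u/L .
\end{equation}
Its \emph{value} is $\sum_{u,v}f_{uv}$. Maximizing the value is a linear program with matrix entries in $\{0,\pm1\}$, so it takes polynomial time \cite{Tar86}.

The flow tells us which averages of the data to look at. If $P_u$ is true at a signal of low energy, then typically so are the $Q_v$ that it feeds. A low average over these receivers therefore refutes $P_u$, while a high average shows that moving the receivers reduces the error. The last constraint in \eqref{eq:flow} keeps the noise in the average small.

\medskip\noindent\textbf{The map $\mathsf{Refine}(\theta^0,r,V)$.}
Let $t_j=r(1-\gamma)^j$ for $0\le j<J^2$. For each offset $o\in\{0,\dots,J-1\}$ we perform a \emph{sweep}. It starts from $z^o=\theta^0$, with unassigned mass $\mu_v=1$ at each $v\in[n]$. For $j=o,o+J,\dots,o+(J-1)J$ in this order, and for each sign $s$, the sweep runs a \emph{phase} with $t=t_j$. A phase sets $w=\mu$ and repeats the following \emph{round} $K$ times.
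\begin{enumerate}
\item Compute a $w$-flow $f$ of maximum value.
\item Take the next copy $\tilde y$. Say that $u$ \emph{passes} if
\[
\sum_vf_{uv}\,s(\tilde y_v-\theta_v^0)\ge(1-2\kappa)\,t\,\fout_u+\eta tw_u ,
\]
and that it \emph{fails} otherwise.
\item Let $p_v=\sum_{u\text{ passes}}f_{uv}$ and $h_v=\fout_v\1(v\text{ fails})$. Update
\[
z^o\leftarrow z^o+st\,p,\qquad \mu\leftarrow\mu-p,\qquad w\leftarrow\min(\fin-p,\ w-h).
\]
\end{enumerate}
All sweeps use the same $2JK$ copies in the same order. The output is the average of the $z^o$.

\subsection{The estimator}

Let $\mathcal V$ consist of the numbers $2^jc_e$ with $c_e<\infty$ and $0\le j\le\lceil\log_2m\rceil$, together with one $V_0>0$ such that $\Lambda_0V_0<\min_ec_e$. Then $|\mathcal V|\le S^2$. Let $R_i=2^{K-i}\sigma$ and let $z_0$ be the first copy. For each $V\in\mathcal V$ and $0\le i<K$, set
\[
z_{i+1}=\mathsf{Refine}\big(\mathsf{Round}(z_i,2R_i,V),\ 4\alpha R_i,\ V\big).
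\]
Step $i$ uses its own block of $2JK$ copies, shared by all $V$. Finally, $\hat\theta$ is the vector closest to the last copy among all the $z_i$, over all $i\le K$ and $V\in\mathcal V$.

\section{Other energies}

\subsection{Convex potentials}

For convex models the gray levels may be continuous, and the benchmark is the minimax risk of the model itself. Let $F$ be given by \eqref{eq:F} on $[0,1]^N$, with convex $\phi_e:[0,1]^2\to[0,\infty]$. We assume that the infimum of $\phi_e$ over a rectangle can be computed in polynomial time. Let $\cK(V)\subset[0,1]^n$ be the projection of $\{F\le V\}$.

\begin{theorem}\label{thm:convex}
Let $V>0$, and suppose that $\{F\le V/2\}$ contains an axis-parallel cube of known side $\tau>0$. Put $S_*=4Nm/(\tau\min(\sigma,1))$. There is an estimator, computable in time polynomial in $S_*$, such that
\[
\sup_{\theta^*\in\cK(V)}\E\|\hat\theta-\theta^*\|^2\le(\log_2S_*)^C\big(\cR(\cK(V),\sigma)+\sigma^2\big).
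\]
\end{theorem}

The proof is in the Appendix, Subsection~\ref{pf:convex}. The potentials need not be submodular, symmetric, or functions of $\theta_u-\theta_v$. For instance, the theorem covers polytopes with two variables per inequality.

\subsection{Binary constraints of higher arity}

Let $A=\{0,1\}$ and let $\Gamma$ be a finite set of relations on $A$. A \emph{$\Gamma$-energy} is a sum of $m$ terms $c_e\1((\theta_{u_1},\dots,\theta_{u_b})\notin T_e)$, with $c_e\in(0,\infty]$ and $T_e\in\Gamma\cup\{\{0\},\{1\}\}$. Its size is $S=2N+m$. Any nonnegative penalty on a fixed number of binary pixels is within a constant factor of such a term.

Call $\Gamma$ \emph{tame} if, for one of the following three lists, every relation of $\Gamma$ is a conjunction of clauses from that list:
\begin{enumerate}
\item[(a)] clauses with at most two literals;
\item[(b)] $x$, $\ x\Rightarrow x'$, and $\neg x_1\vee\dots\vee\neg x_b$;
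\item[(c)] $\neg x$, $\ x\Rightarrow x'$, and $x_1\vee\dots\vee x_b$.
\end{enumerate}

Two problems are widely conjectured to have no randomized polynomial time algorithm. \emph{Planted clique} asks to distinguish $G(p,1/2)$, with constant advantage, from the same graph with a clique of size $\lceil p^{1/3}\rceil$ planted at random. \emph{Noisy parity} asks to recover $x\in\mathbb F_2^p$, with constant probability, from polynomially many uniformly random linear equations, each wrong independently with probability $1/4$.

\begin{theorem}[Dichotomy for binary images]\label{thm:dichotomy}
If $\Gamma$ is tame, then Theorem~\ref{thm:main} and Corollary~\ref{cor:minimax} hold for all $\Gamma$-energies, for a variant of the estimator and with constants depending on $\Gamma$.

If $\Gamma$ is not tame, suppose that a polynomial time estimator, given $V$, achieves \eqref{eq:minimax} with $\Lambda=S^{1/40}$ and probability $2/3$ for all $\Gamma$-energies. Then planted clique or noisy parity has a randomized polynomial time algorithm.
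\end{theorem}

Under these conjectures, the price of efficient computation is therefore either polylogarithmic or polynomial. The proof is in the Appendix, Subsection~\ref{pf:dich}.

\section{Applications to nonparametric regression}

\subsection{Total variation and H\"older classes}

Theorem~\ref{thm:convex} applies to $\sum_ec_e|\theta_{u_e}-\theta_{v_e}|^p$ for every weighted graph and every $p\ge1$, with $\tau=\min(1,V/(2\sum_ec_e))$. The same holds for directed TV, in which the absolute value is replaced by the positive part. Hypergraph TV \cite{HSJR13} sums $\max_{v\in e}\theta_v-\min_{v\in e}\theta_v$ over hyperedges $e$. It becomes pairwise with two latent variables per hyperedge, which bound its pixels from above and below.

H\"older balls correspond to the hard constraints $|\theta_u-\theta_v|\le d_{uv}$, with $\tau=\min(1,\min_{u\ne v} d_{uv})$. The estimator is thus near minimax for them in every dimension and for every design.

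\subsection{Cartoon images}

Take $A=\{0,1\}$ and let $E$ be the perimeter of the foreground in any graph, directed graph or hypergraph. One may add penalties on area, on pixels that should differ, and on forbidden pairs of foreground pixels. Corollary~\ref{cor:minimax} applies to all these models at every signal-to-noise ratio. Its benchmark is the minimax risk over the binary images themselves, which can be much smaller than the risk over a convex relaxation.

\subsection{Isotonic arrays}

Theorem~\ref{thm:convex} with $\tau=1/n$ gives a near minimax estimator for bounded isotonic regression on every partial order. Theorem~\ref{thm:main} also gives faster rates at simple signals. The next rate is known for a dedicated estimator \cite{DZ20}; we include it to show how the critical radius is evaluated.

\begin{proposition}
Let $E$ be zero on the isotonic $A$-valued arrays on a $d$-dimensional grid and infinite elsewhere. If $\theta^*\in\Theta(0)$ is constant on each of $k$ boxes that partition the grid, then $\mathsf{MSE}(\hat\theta)\le\ell^{C(d)}\sigma^2k/n$ with probability at least $1-\delta$.
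\end{proposition}

\begin{proof}
Let $\beta=1/(32d^2\Lambda^2)$. Cut each side of each box into $O(\ell/\beta)$ intervals, so that an interval with more than one point has at most $\beta$ times as many points as lie on either side of it. Averaging a nonnegative nonincreasing sequence $x$ over these intervals has squared error at most $\beta\sum_ii(x_i^2-x_{i+1}^2)\le\beta\|x\|^2$. Splitting into positive and negative parts gives $2\beta\|x\|^2$ for any monotone sequence.

For $\theta\in\Theta(0)$, the difference $\theta-\theta^*$ is isotonic on each box. Averaging it over products of intervals moves it by at most $d\sqrt{2\beta}\,\|\theta-\theta^*\|=\|\theta-\theta^*\|/(4\Lambda)$. A packing as in the definition of $\rho_\Lambda(\theta^*)$ therefore projects to an $r/(2\Lambda)$-separated subset of a ball of radius $r$ in dimension at most $k(C\ell/\beta)^d$. Comparing volumes gives $\rho_\Lambda(\theta^*)^2\le\Lambda^2\sigma^2k(C\ell/\beta)^d\log(5\Lambda)$.
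\end{proof}

\appendix
\section{Proofs}

\subsection{Proof of the main theorem}\label{pf:main}

Let $\xi$ denote the noise of a copy. Let $\Omega$ be the event that $|\langle a,\xi\rangle|\le\nu\|a\|$ in all of the following cases:
\begin{itemize}
\item for the first copy, $a$ is a coordinate vector;
\item for the copy used in a round, $a$ is a row $(f_{uv})_v$ of the flow of that round;
\item for the last copy, $a=z_i-\theta^*$ for one of the candidates $z_i$.
\end{itemize}
Each $a$ depends only on earlier copies, and there are at most $S^3J$ of them per copy. A union bound gives $\mathbb P(\Omega)\ge1-\delta$. We work on $\Omega$.

Fix $\bar\theta\in A^N$ of finite energy, and choose $V\in\mathcal V$ such that
\begin{equation}\label{eq:V}
E(\bar\theta)\le V,\qquad\Theta(\Lambda_0V)\subset\Theta(\Lambda E(\bar\theta)).
\end{equation}
If $E(\bar\theta)=0$, take $V_0$. Otherwise $c_e\le E(\bar\theta)\le mc_e$ for the heaviest violated term, so some $V\in\mathcal V$ lies in $[E(\bar\theta),2E(\bar\theta)]$. Put
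\[
r^*=\max\big\{\rho_\Lambda(\bar\theta),\ \Lambda\sigma,\ \|\bar\theta-\theta^*\|/\eta\big\}.
\]

\begin{proposition}\label{prop:contract}
Suppose that
\begin{equation}\label{eq:hyp}
r>r^*,\qquad E(\theta^0)\le\alpha^2V,\qquad\|\bar\theta-\theta^0\|\le r .
\end{equation}
Then on $\Omega$, the call $z=\mathsf{Refine}(\theta^0,r,V)$ satisfies $\|z-\theta^*\|\le5\sqrt\kappa\,r=r/(8\alpha)$.
\end{proposition}

We prove this in the next two subsections, and first deduce the theorem. By \eqref{eq:K}, $\|z_0-\theta^*\|\le R_0$. Suppose that $\|z_i-\theta^*\|\le R_i$ and that $r=4\alpha R_i>r^*$. Then $\|\bar\theta-\theta^*\|\le\eta r\le R_i$, so $\|\bar\theta-z_i\|\le2R_i$. Lemma~\ref{lem:round} gives \eqref{eq:hyp}, and hence $\|z_{i+1}-\theta^*\|\le R_{i+1}$.

Since $4\alpha R_K\le\Lambda\sigma$, there is a first $i\le K$ with $4\alpha R_i\le r^*$, and then $\|z_i-\theta^*\|\le r^*/4$. By the choice of $\hat\theta$,
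\[
\|\hat\theta-\theta^*\|^2-\|z_i-\theta^*\|^2\le2\langle\xi,\hat\theta-z_i\rangle\le2\nu\big(\|\hat\theta-\theta^*\|+\|z_i-\theta^*\|\big).
\]
Thus $\|\hat\theta-\theta^*\|\le r^*/4+2\nu$. The theorem follows because $\Lambda\ge1/\eta$ and $\Lambda\sigma\ge4\nu$. \qed

\subsection{A small flow yields a packing}\label{pf:flow}

Assume \eqref{eq:V} and \eqref{eq:hyp}. Let $X$ be the set of literals true at $\bar\theta$, and let $\Delta=\bar\theta-\theta^0$. For a phase with parameters $(t,s)$, define
\[
B=\{v\in[n]:s\Delta_v\ge t\},\qquad B'=\{v\in[n]:s\Delta_v\ge(1-\gamma)t\}.
\]
Then $P_v\in X$ if and only if $v\in B$, and $Q_v\in X$ if and only if $v\in B'$. Also $|B|\le k$. Call a $w$-flow \emph{inner} if its paths stay in $X$ and $f_{uv}=0$ unless $u,v\in B$.

\begin{lemma}\label{lem:flow}
For every $w\in[0,1]^n$, some inner $w$-flow has value at least $w(B)-\eta k$.
\end{lemma}

\begin{proof}
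Suppose that the maximum value is $\Phi<w(B)-\eta k$. We construct a packing that contradicts $r>\rho_\Lambda(\bar\theta)$.

\smallskip\noindent\emph{Step 1: duality.}
By linear programming duality, there are $a_u,b_v,\pi_{uv}\ge0$ for $u,v\in B$, and lengths $x_e\ge0$ on the arcs inside $X$, with the following properties. Arcs of infinite cost have length zero. With $\mathrm d$ the directed distance inside $X$, and $\tau_u=a_u+b_u+\sum_v\pi_{uv}/L$,
\[
a_u+b_v+\pi_{uv}+\mathrm d(P_u,Q_v)\ge1,\qquad \sum_{u\in B}w_u\tau_u+\lambda\sum_ec_ex_e=\Phi\le k .
\]
In particular $\sum_{u\in B}w_u(1-\tau_u)>\eta k$. The terms with $\tau_u>1-\eta/2$ contribute at most $\eta k/2$, and every term is at most one. So at least $\eta k/2$ indices have $\tau_u\le1-\eta/2$. Sort them by the value of $b_u\in[0,1)$ into intervals of length $\eta/8$. The largest group $W\subset B$ satisfies
\[
|W|\ge\eta^2k/16,\qquad \pi_{uv}+\mathrm d(P_u,Q_v)\ge3\eta/8\quad\text{for all }u,v\in W.
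\]
Since $\sum_v\pi_{uv}\le L$ for $u\in W$, it follows that
\begin{equation}\label{eq:near}
\#\{v\in W:\mathrm d(P_u,Q_v)\le\eta/4\}\le D:=8L/\eta\qquad(u\in W).
\end{equation}

\smallskip\noindent\emph{Step 2: images of low energy.}
For $\zeta\in[0,\eta/4]$ and $U\subset W$, let $Y_U$ be the set of literals of $X$ at distance at most $\zeta$ from some $P_u$ with $u\in U$. It is closed under inclusion arcs. Let $\mathrm{cut}(U)$ be the total cost of the arcs from $Y_U$ to $X\setminus Y_U$.

For $v\in[N]$, the rays $I$ with $(v,I)\in Y_U$ intersect in an interval of $A$ that contains $\bar\theta_v$. Let $\theta^U_v$ be the point of this interval closest to $\theta^0_v$. Then $\theta^U$ lies between $\theta^0$ and $\bar\theta$ in each coordinate, so $\|\theta^U-\bar\theta\|\le r$. All literals of $Y_U$ are true at $\theta^U$. Conversely,
\begin{equation}\label{eq:lit}
\text{a literal true at $\theta^U$ and false at $\theta^0$ belongs to $Y_U$.}
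\end{equation}
Indeed, say $\theta_v^U>\theta_v^0$. Then the literal $\theta_v\ge\theta^U_v$ is in $Y_U$, and its ray is contained in every ray that contains $\theta^U_v$ but not $\theta^0_v$.

We claim that
\begin{equation}\label{eq:energy}
E(\theta^U)\le E(\bar\theta)+E(\theta^0)+\mathrm{cut}(U).
\end{equation}
Take a term whose literals $(u,I)$ and $(v,I')$ are both true at $\theta^U$, but not both at $\bar\theta$ and not both at $\theta^0$. Each is true at $\bar\theta$ or at $\theta^0$, because $\theta^U$ lies between them. So, up to exchanging the two, $(u,I)$ is true at $\bar\theta$ and false at $\theta^0$, while $(v,I')$ is false at $\bar\theta$. By \eqref{eq:lit}, $(u,I)\in Y_U$. The literal $(v,(I')^c)$ lies in $X$, and it is not in $Y_U$ since it is false at $\theta^U$. Hence an arc of this term is counted in $\mathrm{cut}(U)$, which proves \eqref{eq:energy}.

For $0\le j\le2\ell$, let $U_j$ contain each element of $W$ independently with probability $1-\exp(-2^{-j})$. If $\zeta$ is uniform, an arc $e$ inside $X$ leaves $Y_U$ with probability at most $4x_e/\eta$. The mean of $\mathrm{cut}(U)$ is then at most $4k/(\eta\lambda)=8V/\eta^3$ for each $U$. We may therefore fix $\zeta$ so that $\sum_{j=1}^{2\ell}\E\,\mathrm{cut}(U_j)\le16\ell V/\eta^3$. By \eqref{eq:energy} and Markov's inequality,
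\begin{equation}\label{eq:half}
\mathbb P\big(E(\theta^{U_j})\le\Lambda_0V\big)\ge1/2\qquad(1\le j\le2\ell).
\end{equation}

\smallskip\noindent\emph{Step 3: two random images are far apart.}
For $v\in W$, let $g_v(U)$ be the projection onto $[0,1]$ of
\[
\frac{s(\theta^U_v-\theta^0_v)-(1-\gamma)t}{\gamma t},
\]
and let $G(U)=\sum_{v\in W}g_v(U)$. Since $Y_U=\bigcup_{u\in U}Y_{\{u\}}$, we have $g_v(U)=\max_{u\in U}g_v(\{u\})$, with $g_v(\emptyset)=0$. Moreover $g_u(\{u\})=1$. If $g_v(\{u\})>0$, then $Q_v\in Y_{\{u\}}$ by \eqref{eq:lit}, so $G(\{u\})\le D$ by \eqref{eq:near}. Consequently
\[
0\le G(U)-G(U\setminus\{u\})\le D,\qquad\sum_u\big(G(U)-G(U\setminus\{u\})\big)\le G(U).
\]
This says that $G/D$ is self-bounding. A self-bounding function $Z$ of independent variables deviates from its mean by $x$, in a given direction, with probability at most $\exp(-x^2/(2\E Z+2x/3))$ \cite[Theorem~6.12]{BLM13}.

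We have $\E G(U_0)\ge|W|/2$ and $\E G(U_{2\ell})\le4^{-\ell}|W|^2\le|W|/4$. With $\omega=|W|/(32\ell)$, some $j\ge1$ thus has $\E G(U_{j-1})-\E G(U_j)\ge4\omega$. Let $U,U'$ be independent copies of $U_j$. Their union has the law of $U_{j-1}$, and $\|g(U)-g(U')\|_1\ge G(U\cup U')-G(U)$. Applying the tail bound to both terms,
\[
\mathbb P\big(\|g(U)-g(U')\|_1<2\omega\big)\le2e^{-\chi},\qquad
\chi=\frac{\omega^2}{3D|W|}\ge\frac{\eta^5r^2}{10^6\ell^2\nu^2}\ge\frac{4r^2}{(\Lambda\sigma)^2},
\]
where the last step uses \eqref{eq:Lambda}.

\smallskip\noindent\emph{Step 4: the packing.}
Among the sets $U$ with $E(\theta^U)\le\Lambda_0V$, choose a maximal family whose vectors $g(U)$ are $\omega$-separated in $\ell_1$. Let $M$ be its size. Assign every such $U$ to a member at distance less than $\omega$. By \eqref{eq:half} and the Cauchy--Schwarz inequality, two independent copies of $U_j$ are assigned to the same member with probability at least $1/(4M)$. Step 3 then gives $M\ge e^\chi/8$. As $r\ge\Lambda\sigma$, this implies $\log M\ge r^2/(\Lambda\sigma)^2$.

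Two distinct members satisfy
\[
\|\theta^U-\theta^{U'}\|\ge\frac{\gamma t\omega}{\sqrt{|W|}}\ge\frac{\gamma\eta r}{128\,\ell}\ge\frac r\Lambda,
\]
using only the coordinates in $W$. In view of \eqref{eq:V}, we get $\rho_\Lambda(\bar\theta)\ge r$, a contradiction.
\end{proof}

\subsection{A large flow reduces the error}

We now prove Proposition~\ref{prop:contract}. Let $\Delta^*=\theta^*-\theta^0$, so that $\|\Delta\|\le r$ and $\|\Delta^*-\Delta\|\le\eta r$. The arcs leaving $X$ can carry at most
\begin{equation}\label{eq:leak}
2\lambda E(\bar\theta)\le\eta^2k
\end{equation}
units of flow. By \eqref{eq:flow}, the row $(f_{uv})_v$ has norm at most $w_u/\sqrt L=\eta tw_u/\nu$. Hence on $\Omega$,
\begin{align}
u\text{ passes}&\ \Longrightarrow\ \textstyle\sum_vf_{uv}\,s\Delta^*_v\ge(1-2\kappa)\,t\,\fout_u,\label{eq:pass}\\
u\text{ fails}&\ \Longrightarrow\ \textstyle\sum_vf_{uv}\,s\Delta^*_v\le(1-2\kappa)\,t\,\fout_u+2\eta tw_u.\label{eq:fail}
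\end{align}

\smallskip\noindent\emph{Step 1: one round.}
Let $w'=\min(\fin-p,w-h)$ be the updated weights, and call $d=w-p-w'$ the \emph{dropped} mass. Considering the two cases of the minimum,
\[
0\le d\le(w-\fin)+h .
\]
The round increases $\mu-w$ by $d$, so $0\le w\le\mu$ throughout. The vectors $\fin-p$ and $h$ have the same sum, namely the flow sent by failing indices. Bounding the minimum by the average gives $w'([n])\le w([n])/2$.

We show that little mass is dropped on $B$. Remove from $f$ all paths that meet $X$. Such a path ends in $X$ or leaves $X$, so by \eqref{eq:leak} the removed value is at most $\fin(B')+\eta^2k$. The remaining paths use no arc inside $X$, no sender in $B$ and no receiver in $B'$. We can therefore add the inner flow of Lemma~\ref{lem:flow} and obtain a $w$-flow. Since $f$ has maximum value, $\fin(B')+\eta^2k\ge w(B)-\eta k$. Hence
\[
(w-\fin)(B)\le(w-\fin)(B')\le|B'\setminus B|+2\eta k .
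\]

Next let $b_v$ be the flow that $v$ receives from failing senders in $B$. Then $0\le b_v\le1$ and $b([n])=h(B)\le k$. By \eqref{eq:leak}, $b$ has mass at most $\eta^2k$ outside $B'$. The Cauchy--Schwarz inequality and the identity $\sqrt k\,r=tk$ give
\[
\langle b,s\Delta\rangle\ge(1-\gamma)t\big(h(B)-\eta^2k\big)-\eta tk,\qquad|\langle b,\Delta^*-\Delta\rangle|\le\eta tk .
\]
As $\gamma\le\kappa$, we obtain $\langle b,s\Delta^*\rangle\ge(1-\kappa)t\,h(B)-3\eta tk$. On the other hand, summing \eqref{eq:fail} gives $\langle b,s\Delta^*\rangle\le(1-2\kappa)t\,h(B)+2\eta tk$. Thus $h(B)\le5\eta k/\kappa$, and
\begin{equation}\label{eq:drop}
t^2d(B)\le t^2|B'\setminus B|+7\eta r^2/\kappa .
\end{equation}

\smallskip\noindent\emph{Step 2: one sweep.}
Let $\mu^{\rm end}$ be the unassigned mass at the end of a phase. It is the sum of the masses dropped in that phase and of the final $w$, whose total is at most $n2^{-K}$. Put $T_o=\sum t^2|B'\setminus B|$, summed over the $2J$ phases of the sweep with offset $o$. By \eqref{eq:drop}, \eqref{eq:K} and the choice of $\eta$,
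\begin{equation}\label{eq:left}
\sum_{\rm phases}t^2\mu^{\rm end}(B)\le KT_o+8\kappa r^2 .
\end{equation}

Define a random variable $Z_v$ as follows. Each round of the sweep gives probability $p_v$ to the value $st$, and the mass left unassigned at the end goes to $0$. Below, expectations refer to these variables only. We have $z^o=\theta^0+\E Z$. Let $\Sigma=\sum_v\E Z_v^2$. Multiplying \eqref{eq:pass} by $t$ and summing over all rounds and passing indices gives $\langle\E Z,\Delta^*\rangle\ge(1-2\kappa)\Sigma$. Therefore
\begin{equation}\label{eq:upper}
\|z^o-\theta^*\|^2\le\sum_v\E(Z_v-\Delta^*_v)^2\le\|\Delta^*\|^2-(1-4\kappa)\Sigma .
\end{equation}

It remains to bound $\Sigma$ from below. The square of the lowest level of the sweep is at most $r^2e^{-2\kappa(J-1)}\le\kappa r^2/n$. The coordinates with $|\Delta_v|$ below that level thus contribute at most $\kappa r^2$ to $\|\Delta\|^2$.

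For any other $v$, let $t$ be the largest level of the sweep with $t\le|\Delta_v|$. Then $t\ge(1-\gamma)^J|\Delta_v|\ge(1-\kappa)|\Delta_v|$. In the phase with level $t$ and the sign of $\Delta_v$, we have $v\in B$. All mass assigned up to the end of that phase has $|Z_v|\ge t$, so $\E Z_v^2\ge t^2(1-\mu_v^{\rm end})$. Summing over $v$ and using \eqref{eq:left},
\[
\Sigma\ge(1-2\kappa)\big(\|\Delta\|^2-\kappa r^2\big)-8\kappa r^2-KT_o\ge\|\Delta\|^2-11\kappa r^2-KT_o .
\]
Since $\|\Delta^*\|^2\le\|\Delta\|^2+3\kappa r^2$, inequality \eqref{eq:upper} yields $\|z^o-\theta^*\|^2\le18\kappa r^2+KT_o$.

\smallskip\noindent\emph{Step 3: averaging.}
A coordinate $v$ lies in $B'\setminus B$ for at most one pair $(t_j,s)$, and then $t_j\le2|\Delta_v|$. Hence $\sum_oT_o\le4r^2$. By convexity of the squared norm,
\[
\|z-\theta^*\|^2\le18\kappa r^2+4Kr^2/J=22\kappa r^2 ,
\]
which proves the proposition. \qed

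\subsection{Estimation rate for convex potentials}\label{pf:convex}

In this subsection we prove Theorem~\ref{thm:convex}. Let $A$ be the regular grid of $q$ points in $[0,1]$. A \emph{quadrant} is a product of two rays.

\begin{lemma}\label{lem:stair}
Let $\psi:[0,1]^2\to[0,\infty]$ be convex and monotone in each variable, and let $h>0$. One can compute a family of at most $q^2$ quadrants such that the number $k_h(p)$ of them containing $p\in A^2$ satisfies
\[
\1(\psi(p)\ge2h)\le k_h(p)\le C(\log q)\,\psi(p)/h .
\]
\end{lemma}

\begin{proof}
By reflection, assume that $\psi$ is nondecreasing. Let $Z=\{p\in A^2:\psi(p)\ge2h\}$, and start from the upper quadrants with corners in $Z$. Apply two operations as long as possible: delete a quadrant if the others cover $Z$, and replace two corners by their coordinatewise minimum if $\psi\ge h$ there.

The final family covers $Z$, and $\psi\ge h$ at its corners $(x_i,y_i)$. Order these with $x_i$ increasing and $y_i$ decreasing. No merge is possible, so $\psi(x_{i-2},y_{i-1})<h$. Quadrant $i$ contains a point of $Z$ outside quadrants $i\pm1$, so $\psi(x_{i+1},y_{i-1})\ge2h$.

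Let $p=(x,y)$ be covered, so that $\psi(p)\ge h$, and assume $\psi(p)<\infty$. The quadrants containing $p$ have consecutive indices. If $i-2,\dots,i+1$ are among them, convexity along the row $y_{i-1}$ gives
\[
\psi(p)\ge\psi(x,y_{i-1})\ge h\,\frac{x-x_{i-2}}{x_{i+1}-x_{i-2}} .
\]
Equivalently, $x-x_{i+1}\le(1-h/\psi(p))(x-x_{i-2})$. For all but the last of these indices, $x-x_i\in[1/q,1]$. Hence $k_h(p)\le3(\log q)\psi(p)/h+4$.
\end{proof}

For each $e$ and each of the four orientations $i$, let $\psi_{e,i}(p)$ be the infimum of $\phi_e$ over the closed quadrant of $[0,1]^2$ with corner $p$ and orientation $i$. These functions are convex and monotone in each variable. The point $p$ lies in the convex hull of any four points taken one from each of its quadrants, so $\phi_e=\max_i\psi_{e,i}$.

Apply Lemma~\ref{lem:stair} to each $\psi_{e,i}$ and each $h=2^{-j}V$ with $1\le j\le\lceil\log_2m\rceil+1$. Let $E$ be the sum of all the functions $h\,k_h(\theta_{u_e},\theta_{v_e})$ so obtained, plus an infinite penalty on each set $\{\psi_{e,i}>V\}$, which is a union of quadrants. On $A^N$,
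\[
F\le V\ \Longrightarrow\ E\le C(\log q)\log(2m)\,V,\qquad\text{and}\qquad F\le V+4E .
\]
The second bound holds because any value in $(V/m,V]$ lies in $[2h,4h]$ for one of the chosen $h$.

Put $\beta=\min(\sigma,1)/N$ and $q=\lceil1/(\tau\beta)\rceil+1$. Complete $\theta^*\in\cK(V)$ to a point of $\{F\le V\}$. Its convex combinations with the cube of the statement, with weight $\beta$ on the cube, form a cube of side $\tau\beta$ inside $\{F\le V\}$. This cube contains some $\bar\theta\in A^N$, and $\|\bar\theta-\theta^*\|\le\sigma$.

By the last display, $\Theta(\Lambda E(\bar\theta))\subset\cK(\Lambda'V)$ with $\Lambda'=C\Lambda(\log q)\log(2m)\ge\Lambda$. Contraction by the factor $1/(2\Lambda')$ towards a point of $\{F\le V/2\}$ maps $\cK(\Lambda'V)$ into $\cK(V)$. By scaling, and because the minimax risk is nondecreasing in the noise level,
\[
\cR\big(\Theta(\Lambda E(\bar\theta)),\Lambda\sigma\big)\le4\Lambda'^2\,\cR(\cK(V),\sigma).
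\]
Now apply Theorem~\ref{thm:main} and \eqref{eq:fano} with $\delta=\min(\sigma,1)^2/(2n)$, and project $\hat\theta$ onto $[0,1]^n$. The failure event contributes at most $\sigma^2$ to the risk. Both $S$ and $1/\delta$ are polynomial in $S_*$, which completes the proof. \qed

\subsection{The dichotomy for binary images}\label{pf:dich}

In this subsection we prove Theorem~\ref{thm:dichotomy}.

\smallskip\noindent\emph{Tame constraints.}
Replacing each relation by its clauses changes the energy by a factor depending only on $\Gamma$. Case (a) then gives a quadrant energy, and (c) reduces to (b) by exchanging $0$ and $1$.

In case (b), write $E=E_1+E_2$, where $E_1$ collects the unit clauses and implications. Then $E_2$ is nondecreasing, and $E_1(\theta\wedge\theta')\le E_1(\theta)+E_1(\theta')$. Run the estimator with the network of $E_1$. Only the rounding lemma and the energy bound for the packing need a new argument.

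For Lemma~\ref{lem:round} we use threshold rounding, as in \cite{KSTW01}. Relax the variables to $[0,1]$, charge each clause the positive part of one minus the sum of its literals, and minimize. Let $b$ be the largest clause length, and threshold at a uniform point of $[1-1/(2b),1]$. Each clause is violated with probability at most $2b$ times its charge. The best threshold therefore gives a $2b$-approximation.

In Lemma~\ref{lem:flow}, the argument applied to $E_1$ produces a packing with $E_1(\theta^U)\le\Lambda_0V$. Replace $\theta^U$ by $\theta^U\wedge\bar\theta$ if $s=+1$, and by $\theta^U\wedge\theta^0$ if $s=-1$. The new vector still lies between $\theta^0$ and $\bar\theta$, and it is unchanged on $B\supset W$. Its energy is at most $E_1(\theta^U)+E(\bar\theta)+E(\theta^0)\le2\Lambda_0V$. It suffices to double $\Lambda_0$ in \eqref{eq:Lambda}, in \eqref{eq:V} and in the choice of $V_0$.

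\smallskip\noindent\emph{Other constraints.}
We use the following consequence of Post's classification; see the bases listed in \cite{CKZ08}. If the finite set $\Gamma$ is not tame, then conjunctions of relations of $\Gamma\cup\{\{0\},\{1\}\}$ and equalities, with existentially quantified variables, define all Horn relations, all dual Horn relations, or all affine relations. In particular they define one of
\[
z=x\wedge x',\qquad z=x\vee x',\qquad z=x\oplus x' .
\]
Equalities can be removed by substitution, since none of these relations forces two coordinates to agree. So one of the three gates can be enforced by a bounded number of latent variables and terms of infinite weight. The second gate is symmetric to the first.

Both reductions turn bits into Gaussians by the rejection method of \cite{MW15,BBH18}. Suppose that a bit $b$ has mean $p_0+x/2$, where $p_0\in\{1/4,1/2\}$ is known and $x\in\{0,1\}$ is not. Let $\varphi_x$ be the density of $\mathcal N(x,\sigma^2)$ with $\sigma=\log n$. The function $\varphi_0+2(b-p_0)(\varphi_1-\varphi_0)$ has expectation $\varphi_x$. It is nonnegative on $\{1/2\le\varphi_1/\varphi_0\le2\}$, whose complement has probability $n^{-\omega(1)}$ under both densities. Sampling from its normalized restriction to that set converts $n$ independent bits into an observation from \eqref{eq:model}, up to total variation $o(1)$.

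Least squares over a finite set shows that $\cR(\Theta,\sigma)\le C\sigma^2\log|\Theta|$. An estimator as in the statement thus satisfies, with probability at least $2/3-o(1)$,
\begin{equation}\label{eq:hard}
\|\hat\theta-\theta^*\|^2\le C\Lambda^4(\log n)^2\log\big(2|\Theta(\Lambda V)|\big).
\end{equation}

Suppose that $\wedge$ is available. Take latent bits $x_1,\dots,x_p$, each costing one when it equals one, and observed pixels $\theta_{ij}=x_i\wedge x_j$ for $i<j$. Let $V=\lceil p^{1/3}\rceil$. Given the clique, the edge indicators of the input graph are independent with means $(1+\theta^*_{ij})/2$, where $\theta^*\in\Theta(V)$ is either zero or the indicator of the clique's edges. Here $S=O(p^2)$ and $\log|\Theta(\Lambda V)|\le\Lambda V\log(p+1)$. So \eqref{eq:hard} is $O(p^{1/4}V\log^3p)=o(V^2)$. Comparing $\|\hat\theta\|^2$ with $V^2/8$ solves planted clique.

Suppose that $\oplus$ is available. Take $n=p^3$ noisy equations with coefficient vectors $a_i$, and enforce $\theta_i=\langle a_i,x\rangle \bmod 2$ through latent partial sums. The right-hand sides have means $1/4+\theta^*_i/2$. Here $V=0$, $S=O(p^4)$ and $|\Theta(0)|\le2^p$, so \eqref{eq:hard} is $o(p^2)$. Rounding $\hat\theta$ recovers all but $o(p^2)$ of the noiseless right-hand sides.

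Split the equations into $\lfloor p^2/2\rfloor$ blocks of size $2p$. With probability tending to one, all blocks have rank $p$. Most blocks contain no error, so the most frequent solution among the blocks is $x$. This solves noisy parity. \qed

\end{document}
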